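\documentclass[a4paper,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\def\pf{\noindent\emph{Proof: }}
\def\stop{\hfill$\square$\medskip}
\newcommand{\dbar}{\bar\partial}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bD}{\mathbf D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}

\title{Holomorphic curves in almost complex manifolds: Stable topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

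\begin{document}

\begin{abstract}
We prove a gluing theorem for the $\dbar$ equation whose constants are independent of the number of nodes, and use it to determine the stable homotopy type of spaces of pseudoholomorphic curves. Suppose that a closed symplectic manifold has a nonzero genus zero Gromov--Witten invariant with two point constraints. Then, for an open dense set of tame almost complex structures, the space of regular based holomorphic curves, stabilized by gluing on spheres, is weakly equivalent to the space of all based continuous maps. The domain is any compact Riemann surface, and its boundary may lie on any compact totally real submanifold. This establishes a stability property of the kind proposed by Cohen, Jones and Segal, with no integrability assumption. We also prove an almost complex version of the theorem of Koll\'ar, Miyaoka and Mori on very free curves.
\end{abstract}

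\maketitle

\tableofcontents

\section{Introduction}

A gluing theorem describes the holomorphic curves close to one nodal curve. Parker's regularity theorem \cite{Parker} is a precise description of this kind: node formation is treated as part of a smooth family of domains, and the solutions of the $\dbar$ equation form a well behaved finite dimensional family wherever the linearization is transverse. The neighborhood on which such a theorem applies depends on the curve, and in particular on the number of its nodes. This is harmless for counting curves. It is an obstacle to finding out what the space of all curves looks like, because the expected answer only appears as the degree tends to infinity.

The expected answer goes back to Segal \cite{Segal}, who showed that spaces of holomorphic maps to $\CC\PP^n$ of large degree approximate the corresponding spaces of continuous maps. There are similar results for flag manifolds \cite{Gravesen} and toric varieties \cite{Guest}; see \cite{Tanimoto} for recent work in algebraic geometry. Cohen, Jones and Segal \cite{CJS} asked for which symplectic manifolds $X$, with an almost complex structure $J$, the space of based holomorphic spheres stabilizes under gluing to $\Omega^2X$. When $J$ is not integrable, the only results we know are those of Miller \cite{Miller1,Miller2}, who obtained a surjection in homology through a range of degrees for compatible $J$ on $\CC\PP^2$.

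In this paper we prove stability, for regular curves, whenever a regular sphere with freely movable $1$-jet passes through each point of $X$. We then show that a single Gromov--Witten invariant forces this condition for generic $J$. So, on such a symplectic manifold, the $\dbar$ equation satisfies a parametric $h$-principle once spheres may be glued on, and the stable topology of its solutions does not depend on $J$.

The strategy of cancelling the error in an equation by gluing in many small bubbles is due to Taubes \cite{Taubes} and Donaldson \cite{Donaldson}, in the setting of instantons. Gournay \cite{Gournay} carried it out for a single pseudoholomorphic map, and obtained a Runge theorem under assumptions on the supply of spheres; Theorem \ref{approximation} below is a relative of his result. The use of combs, and the principle that an attached sphere acts as a pole, come from \cite{KMM} and \cite{GHS}. For rationally connected projective manifolds, Oka properties and approximation theorems have recently been proved in \cite{DGX,ADGWX,Wu}, with applications to one-cycles and their families in \cite{HW,IHC}. The ingredients added here are a choice of norm that makes gluing uniform in the number of nodes for any $J$, an induction that produces the required spheres in families, and a way to propagate regular spheres along obstructed ones.

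\subsection{Statement of results}

\

Throughout, $(X,J)$ is a connected smooth almost complex manifold of real dimension $2n$, and $\Sigma$ is a compact connected Riemann surface. If $\Sigma$ has boundary, we fix a compact totally real submanifold $L\subset X$ of dimension $n$. All maps then send $\partial\Sigma$ to $L$, and all vector fields along them are tangent to $L$ on $\partial \Sigma$. Holomorphic means $J$-holomorphic. Write $D_h$ for the linearization of $\dbar$ at $h$, and $\partial\xi$ for the complex linear part of the covariant derivative of a section $\xi$ of $h^*TX$.

\begin{defn}
Let $S$ be a finite set of interior points of $\Sigma$. A holomorphic map $h$ is \emph{$1$-regular} at $S$ if $\xi\mapsto(D_h\xi,\xi|_S)$ is surjective, and \emph{$2$-regular} at $S$ if the following operator is surjective.
\[\bD_h\xi:=(D_h\xi,\ \xi|_S,\ \partial\xi|_S)\]
A holomorphic sphere $v:\PP^1=\CC\cup\{\infty\}\longrightarrow X$ is \emph{free} if it is $1$-regular at $\infty$, and \emph{very free} if it is $2$-regular at $\infty$. Let $G\subset X$ be the set of points $v(\infty)$ with $v$ very free.

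Say that $(X,J)$ is \emph{rationally connected} if $G=X$, and \emph{chain connected} if any two points lie on a connected union of finitely many holomorphic spheres.
\end{defn}

For projective manifolds these terms have their usual meaning, by \cite{KMM}. When $X$ is closed, rational connectedness is an open condition on $J$.

Fix an interior point $z_0\in\Sigma$ and a point $x_0\in X$. Let $\cC$ be the space of continuous maps $\Sigma\longrightarrow X$ sending $z_0$ to $x_0$, and let $\cH\subset\cC$ be the manifold of holomorphic maps that are $1$-regular at $z_0$. Gluing on a free sphere $\sigma$ with $\sigma(\infty)=x_0$, at a point close to $z_0$, defines a map $\#\sigma:\cH\longrightarrow\cH$ up to homotopy; see section \ref{stabilization}. The corresponding operation on $\cC$ is a homotopy equivalence. Choose a sequence $\sigma_1,\sigma_2,\dotsc$ that visits each component of the space of such spheres infinitely often, and let $\cH^+$ be the mapping telescope of
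\[\cH\xrightarrow{\#\sigma_1}\cH\xrightarrow{\#\sigma_2}\cH\longrightarrow\dotsb\ .\]

\begin{thm}\label{main}
If $(X,J)$ is rationally connected, the inclusion $\cH\subset\cC$ induces a weak homotopy equivalence between $\cH^+$ and $\cC$.
\end{thm}

For $\Sigma=\PP^1$ this says that $\cH^+\simeq\Omega^2X$. The proof is at the end of section \ref{stabilization}. The next theorem, proved in section \ref{spheres}, shows that the hypothesis is often satisfied.

\begin{thm}\label{criterion}\
\begin{enumerate}
\item\label{crit1} For any $(X,J)$, the set $G$ is open, and contains every holomorphic sphere that it meets. Consequently, $(X,J)$ is rationally connected if and only if it is chain connected and contains one very free sphere.
\item\label{crit2} Suppose that a closed symplectic manifold $(X,\omega)$ has a nonzero genus zero Gromov--Witten invariant with two point constraints among its insertions. Then $(X,J)$ is rationally connected for an open dense set of $\omega$-tame $J$.
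\end{enumerate}
\end{thm}

Part (\ref{crit2}) needs no positivity assumption on $c_1$. It applies, for example, to projective spaces and to Fano threefolds \cite{Tian}. On $\CC\PP^2$ the conclusion holds for every tame $J$; see Remark \ref{plane}.

The curves that we construct follow a given smooth map over most of the domain.

\begin{thm}\label{approximation}
Suppose that $(X,J)$ is rationally connected. Let $u:\Sigma\longrightarrow X$ be smooth, let $S$ be a finite set of interior points, and let $\theta>0$. There is a holomorphic map $h$, $2$-regular at $S$, with $h|_S=u|_S$ and with any prescribed complex linear derivatives at $S$, which is within distance $\theta$ of $u$ outside finitely many interior discs of total area less than $\theta$. It is homotopic to $u$ with finitely many free spheres attached.
\end{thm}

In particular, any finite subset of $X$ lies on a holomorphic sphere, and $H_2(X,L;\mathbb Z)$ is generated by regular holomorphic curves. Every loop in $L$ that is contractible in $X$ is a uniform limit of boundaries of regular holomorphic discs.

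Theorem \ref{main} also has a converse.

\begin{cor}\label{converse}
Let $X$ be closed and simply connected, let $x_0\in G$, and let $\Sigma=\PP^1$. Then $\cH^+\longrightarrow\Omega^2X$ is a weak equivalence if and only if $(X,J)$ is chain connected.
\end{cor}

These results have three limitations. They are stable statements, and give no range of degrees. They concern regular curves, on which gluing is defined, and we make no claim about the model built from arbitrary chains of spheres in \cite{CJS}. Finally, we do not know if Theorem \ref{criterion}(\ref{crit2}) holds for every tame $J$.

\subsection{Local model for a tooth}

\

This subsection is motivation, and is not used in the proofs. Insert a sphere $v$ at scale $\delta$ at the center of a disc of radius $\epsilon$ with coordinate $y$. From a distance, $v(y/\delta)$ looks like a constant plus a simple pole. If $v$ is very free, we may vary the residue of this pole by any amount much smaller than $\delta$. A pole is a point source for $\dbar$, and the total size of $\dbar u$ on the disc is $O(\epsilon^2)$. So, if $\epsilon^2\ll\delta\ll\epsilon$, a small variation of the sphere should absorb the error on the disc.

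We make this precise by allowing variations of size $\abs{y}^{-3/2}$. Seen from $\Sigma$, such a variation may have a simple pole. Seen from the sphere, it must vanish to second order at $\infty$. Since $3/2$ is not an integer, the two linear problems can be patched without matching residues. The weights in \cite{Parker} have exponents between $0$ and $1$ and force decay into a neck from both ends; ours is monotone along each neck.

\subsection{Geometric setup}\label{setup}

\

Choose a metric on $X$ for which $L$ is totally geodesic, and a connection $\nabla$ with $\nabla J=0$ and torsion $T$. Embed $X$ in $\mathbb R^m$, and let $\pi$ be a smooth retraction of a neighborhood onto $X$. Differences of maps and norms of sections are measured in $\mathbb R^m$. If $X$ is not compact, constants may depend on a compact set containing the images of the maps in question. For any smooth map $f$, put
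\[F_f(\xi):=\Phi_\xi^{-1}\dbar(\exp_f\xi),\qquad D_f\xi:=dF_f(0)\xi=(\nabla\xi+T(\xi,df))^{0,1}\]
where $\Phi_\xi$ is parallel transport along $t\mapsto \exp_f t\xi$. Define $\bD_f$ from $D_f$ as before.

Give $\Sigma$ a conformal metric of constant curvature with geodesic boundary. By uniformization of $\Sigma$ or its double, a unit tangent vector at $z$ determines a holomorphic coordinate $y$ centered at $z$, isometric at $z$, and depending smoothly on the vector. If the vector is tangent to $\partial\Sigma$, this coordinate takes $\partial\Sigma$ to the real axis.

\begin{defn}
A \emph{tooth} is a very free sphere $v$ with $dv(\infty)=0$. Let $\cT\subset\cF$ be the spaces of teeth and of free spheres.

A \emph{comb} consists of a map $u:\Sigma\longrightarrow X$, unit tangent vectors at distinct interior points $z_1,\dotsc,z_N$, and free spheres $v_j$ with $v_j(\infty)=u(z_j)$.
\end{defn}

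By the implicit function theorem, $\cT$ and $\cF$ are manifolds, and $\ev(v):=v(\infty)$ is a submersion on each.

Let $w$ be the coordinate on the $j$th sphere of a comb. Plumbing by $y=\delta w$ at each $z_j$ gives a family of curves. The fiber at $\delta=0$ is the nodal domain of the comb, and the other fibers are identified with $\Sigma$. Fix a cutoff function $\beta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\delta$, the \emph{pregluing} $f_\delta$ of the comb is given near $z_j$ by
\begin{equation}\label{pregluing}
f_\delta:=\pi\Big(\beta\big(\abs y\delta^{-2/3}\big)\,v_j(y/\delta)+\big(1-\beta\big(\abs y\delta^{-2/3}\big)\big)\,u\Big)
\end{equation}
and elsewhere by $u$. A different $\delta$ may be used at each point. A family of maps on a family of curves is called continuous if it is continuous on the total space. In this sense, $f_\delta$ extends continuously to the comb at $\delta=0$.

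We use the following form of the usual gluing theorem, in sections \ref{generic} and \ref{stabilization} only. On a nodal curve, the sections in the definition of $1$-regularity must agree at the nodes.

\begin{prop}\label{standard}
Let $\Sigma_a$ be a family of curves with interior nodes and interior marked points $S$, obtained by plumbing, with data depending continuously on a point $a$ of a locally compact separable metric space $A$. Let $x:A\longrightarrow X^S$ be continuous, and let $A'\subset A$ be closed. Suppose that $h_a:\Sigma_a\longrightarrow X$, for $a\in A'$, is a continuous family of holomorphic maps, $1$-regular at $S$, with $h_a|_S=x(a)$. Then this family extends, with the same properties, to a neighborhood of $A'$.
\end{prop}

Indeed, the usual gluing theorem says that the $1$-regular maps form an open subset of the space of holomorphic maps from fibers, and that the projection of this subset to $A\times X^S$ is locally a product with Euclidean fiber. See \cite[Theorem 1.3]{Parker}, \cite[Appendix B]{Pardon} and \cite{Swaminathan}, and see \cite{FOOO} for curves with boundary; this local analysis does not use a symplectic form. A lift along such a projection always extends from a closed set to a neighborhood. To see this, cover the closed set by a locally finite collection of compact sets whose lifts lie in product charts, and apply Tietze's theorem near each in turn. The same extension property holds for $\ev:\cT\longrightarrow X$.

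\section{Some weighted norms}

\subsection{Allowable sets of points}

\

Let $\epsilon$ be less than a small constant depending on $\Sigma$. Call a finite set $Z=\{z_j\}\subset\Sigma$ \emph{allowable} if its points have distance at least $\epsilon$ from each other and from $S\cup\partial\Sigma$. Call $Z$ a \emph{net} if it is allowable and every point of $\Sigma$ is within $3\epsilon$ of $Z$. For fixed $S$ and small $\epsilon$, any maximal allowable set is a net.

For $0<\delta\leq\epsilon$, define the local scale
\[\lambda(z):=\delta+\min\{\epsilon,\ \operatorname{dist}(z,Z)\}\ .\]
Rescale the coordinate disc of radius $\lambda(z)/10$ about $z$ to the unit disc, and let $\abs{\cdot}_{k,z}$ be the $C^{k,1/2}$ norm there, on the part corresponding to $\Sigma$. One-forms are pulled back as forms, so a fixed smooth one-form $\eta$ has $\abs\eta_{0,z}=O(\lambda(z))$. On the domain and target of $\bD_f$ we use the norms
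\begin{align*}
\norm\xi&:=\sup_z\,(\lambda(z)/\delta)^{3/2}\abs\xi_{1,z}\\
\norm{(\eta,a,b)}&:=\sup_z\,(\lambda(z)/\delta)^{3/2}\abs\eta_{0,z}+(\epsilon/\delta)^{3/2}\max_S(\abs a+\epsilon\abs b)\ .
\end{align*}
Write $\norm\eta$ for $\norm{(\eta,0,0)}$. Note that $\abs\xi_{1,z}\leq\norm\xi$ everywhere. Changing $\lambda$ by a bounded factor changes these norms by a bounded factor.

The \emph{outer norms}, for sections over $\Sigma\setminus Z$, are defined by the same formulas with $\lambda_0:=\min\{\epsilon,\operatorname{dist}(\cdot,Z)\}$ in place of $\lambda$, and with the factor $\delta^{-3/2}$ omitted. An \emph{outer inverse} for $u$ is a right inverse of $\bD_u$ that is bounded in the outer norms.

The letter $C$ denotes constants that may change from line to line. They never depend on $\delta$, $\epsilon$ or the number of points in $Z$, except where these are explicitly fixed.

\subsection{Local estimates}

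\begin{lemma}\label{local estimates}
Suppose that $\abs f_{1,z}$ and $\abs g_{1,z}$ are at most $C_0$. There are $c,C>0$ depending on $C_0$ with the following properties.
\begin{enumerate}
\item If $\abs{f-g}_{1,z}\leq c$, identify $f^*TX$ with $g^*TX$ near $z$ by parallel transport along short geodesics. Then
\[\abs{(D_f-D_g)\xi}_{0,z}\leq C\abs{f-g}_{1,z}\abs\xi_{1,z}\]
and the same bound holds for the difference of the two operators $\partial$.
\item If $\abs\xi_{1,z}\leq c$, then $\abs{(dF_f(\xi)-D_f)\xi'}_{0,z}\leq C\abs\xi_{1,z}\abs{\xi'}_{1,z}$.
\end{enumerate}
\end{lemma}

\pf All these operators are conformally invariant, so we may work on the unit disc. Each expression is a fixed smooth function of the maps, the sections and their first derivatives. The first is linear in $\xi$ and vanishes when $f=g$. The second is linear in $\xi'$ and vanishes when $\xi=0$. Now use that $C^{0,1/2}$ is an algebra, on whose bounded subsets composition with a smooth function is Lipschitz. \stop

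\begin{lemma}\label{error}
Let $\cK\subset\cT$ be compact. Consider a comb with $\norm u_{C^3}\leq C_0$, with allowable attaching points, and with spheres in $\cK$. If $\delta$ is small and $\delta^{2/3}\leq\epsilon/10$, then
\[\abs{f_\delta-u}_{1,z}\leq C(\delta^{2/3}+\delta/\lambda(z)),\qquad\norm{\dbar f_\delta}\leq C(\delta^{1/6}+\epsilon^{5/2}\delta^{-3/2})\]
where $C$ depends on $\cK$ and $C_0$. If $u$ is holomorphic, then $\norm{\dbar f_\delta}\leq C\delta^{1/6}$.
\end{lemma}

\pf Put $r=\delta^{2/3}$ and $x_j=u(z_j)$. For $\abs y\leq 3r$ we have
\[\abs{u-x_j}_{1,z}\leq C\lambda,\qquad\abs{v_j(y/\delta)-x_j}_{1,z}\leq C(\delta/\lambda)^2\]
where the second bound uses $dv_j(\infty)=0$. This gives the first estimate.

On $r/2\leq\abs y\leq3r$, both quantities are $O(r)$, so $\abs{\dbar f_\delta}_{0,z}\leq Cr$. The weight there is comparable to $(r/\delta)^{3/2}=\delta^{-1/2}$, so this region contributes $O(\delta^{1/6})$. Inside it, $f_\delta$ is holomorphic. Outside it, $f_\delta=u$ and $\abs{\dbar u}_{0,z}\leq C\epsilon$, and the weight is at most $C(\epsilon/\delta)^{3/2}$. \stop

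\section{Analysis of the $\dbar$ equation with many necks}

\subsection{Inverses with poles}

\

We need outer inverses in two situations: for any $u$ when $Z$ is a fine net, and for a fixed sphere when $Z$ is confined to a small open set. Both use the Cauchy transform $Kg(y)=\frac1\pi\int g(y')(y-y')^{-1}$, and the identity
\begin{equation}\label{cauchy}
\int_\CC\abs{y'}^{-3/2}\abs{y-y'}^{-1}=c\abs y^{-1/2}
\end{equation}
which follows from scaling, since the integral converges.

\begin{lemma}\label{punctured disc}
Let $D=\dbar+A$ be a smooth real linear Cauchy--Riemann operator near $0\in\CC$, and let $k\in\mathbb Z$. Use the local scale $\abs y$ and the weight $\abs y^{1/2-k}$. For $\eta$ of finite weighted norm, the equation $D\xi=\eta$ can be solved on a small punctured disc, with $\xi$ a bounded linear function of $\eta$ in the weighted norms.
\end{lemma}

\pf By (\ref{cauchy}) and the interior Schauder estimate, $y^kKy^{-k}$ is a bounded right inverse of $\dbar$ on $\CC\setminus0$. If $A$ is cut off outside a disc of radius $r$, it has operator norm $O(r)$. For small $r$, a Neumann series gives a right inverse of the perturbed operator. \stop

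\begin{lemma}\label{net inverse}
Suppose that $\norm u_{C^3}\leq C_0$, and that the points of $S$ have distance at least $1/C_0$ from each other and from $\partial\Sigma$. There are $\epsilon_0$ and $C$, depending on $C_0$, such that for any net with $\epsilon\leq\epsilon_0$, the map $u$ has an outer inverse of norm at most $C$.
\end{lemma}

\pf We first treat a flat model with $\epsilon=1$. Let $Z\subset\CC$ be $\frac12$-separated, with every point of $\CC$ within distance $10$ of $Z$. A form $\eta=g\,d\bar y$ of outer norm $1$ has $\abs g\leq C\lambda_0^{-5/2}$.

Divide $\CC$ into unit squares $Q_i$ with centers $c_i$. Let $p_i(y)$ be the product of $y-a$ over the points $a\in Z$ with $\abs{a-c_i}\leq50$. There are at least two factors, and a bounded number of them. So
\[\abs{p_i}\leq C\lambda_0\ \text{ on }Q_i,\qquad\abs{p_i(y)}\geq C^{-1}\lambda_0(y)(1+\abs{y-c_i})^2\ \text{ on }\CC\ .\]
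By (\ref{cauchy}), $\abs{K(1_{Q_i}p_ig)}\leq C\lambda_0^{-1/2}(1+\abs{y-c_i})^{-1}$. Therefore
\[\xi:=\sum_ip_i^{-1}K(1_{Q_i}p_ig)\quad\text{satisfies}\quad\abs\xi\leq C\lambda_0^{-3/2}\sum_i(1+\abs{y-c_i})^{-3}\leq C\lambda_0^{-3/2}\ .\]
We have $\dbar\xi=\eta$ off $Z$, and the Schauder estimate bounds $\xi$ in the outer norm.

Given one marked point $s$ at distance at least $\frac12$ from $Z$, we can prescribe $\xi(s)$ and $\partial\xi(s)$ by adding a function $(\alpha+\alpha'(y-s))/(y-a)$, where $a$ is a point of $Z$ closest to $s$. This preserves the bounds.

On the upper half plane, with $Z$ at distance at least $\frac12$ from the real axis, reflect $Z$ and extend $g$ by $g(\bar y)=\overline{g(y)}$. Construct $\xi$ as above, and average it with $\overline{\xi(\bar y)}$. The result is real on the boundary and has the same pointwise bound. The boundary Schauder estimate then bounds its outer norm.

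Now fix a large $M$, and take $\epsilon$ much smaller than $1/M$. Choose functions $\psi_i$ on $\Sigma$ with $\sum\psi_i^2=1$, each supported in a disc of radius $M\epsilon$ that is interior or centered on $\partial\Sigma$. We may arrange that these discs have overlap bounded by an absolute constant, that $\abs{d\psi_i}_{0,z}\leq C/M$, and that near each point of $S$ one of the $\psi_i$ equals $1$. Each disc contains at most one point of $S$, and the boundary discs contain none.

Rescale each disc by $1/\epsilon$, and extend the nearby part of $Z$ to a set of the kind used in the flat model. Trivialize $u^*TX$ on the disc by a complex frame with uniformly bounded derivatives before rescaling, spanning $TL$ along the boundary. In this frame, $\bD_u$ differs from the flat operator by a term of norm $O(\epsilon)$.

Let $R_i$ be the flat inverse on the $i$th disc. Then $R':=\sum\psi_iR_i\psi_i$ is uniformly bounded, where the data at each point of $S$ go to the disc whose $\psi_i$ equals $1$ there. Moreover $\norm{\bD_uR'-1}\leq C(1/M+\epsilon)$. Choose $M$, and then $\epsilon_0$, to make this at most $\frac12$. The required inverse is $R'(\bD_uR')^{-1}$. \stop

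\begin{lemma}\label{finite inverse}
Let $u$ be a holomorphic sphere, let $S=\{\infty\}$, and let $U\subset\CC$ be nonempty and open. There is a finite set $Z\subset U$ for which $u$ has an outer inverse. If $u$ is constant, any nonempty finite $Z\subset\CC$ will do.
\end{lemma}

\pf Consider $\bD_u$ on the ordinary H\"older spaces over $\PP^1$. It is Fredholm. Let $E$ be its cokernel.

Each class in $E$ has a smooth representative $(\eta,a,b)$. By subtracting the image of a smooth section with a suitable $1$-jet at $\infty$, we may assume that $a$, $b$ and $\eta(\infty)$ vanish. Then Lemma \ref{punctured disc} with $k=2$ solves $D_u\xi=\eta$ near $\infty$, with $\xi$ vanishing to second order. This $\xi$ is smooth by elliptic regularity. Cutting it off shows that each class is represented by $(\eta,0,0)$, with $\eta$ smooth and zero near $\infty$.

A functional $\ell$ on $E$ is therefore determined by its values on such forms. By elliptic regularity, these are given by $\re\int\phi\wedge\eta$, where $\phi$ is a smooth solution on $\CC$ of the adjoint equation. If $\ell\neq0$, the zeros of $\phi$ are isolated, by the similarity principle. As $E$ has finite dimension, we can choose a finite $Z\subset U$ on which no nonzero such $\phi$ vanishes identically.

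For $z_j\in Z$ and $c\in T_{u(z_j)}X$, Lemma \ref{punctured disc} with $k=0$ corrects $c/y$ to a solution $\xi=c/y+O(\abs y^{-1/2})$ of $D_u\xi=0$ on a punctured disc about $z_j$. Let $\chi$ be a cutoff function equal to $1$ near $z_j$. The form $D_u(\chi\xi)$ vanishes near $z_j$, so it defines a class in $E$. By Stokes' theorem, the value of $\ell$ on this class is $\pm\re(2\pi i\,\phi_j(c))$, where $\phi(z_j)=\phi_jdy$. Hence these classes span $E$.

So there is a finite dimensional space of sections with poles on $Z$, of finite outer norm, whose image spans $E$. If $u$ is constant, the sections $c/(z-z_1)$ form such a space, because $(D_u,\ev)$ is bijective and these sections have arbitrary derivative at $\infty$.

It follows that $\bD_u$ has a bounded right inverse from the ordinary H\"older space to the outer space. Given data of finite outer norm, first solve near each $z_j$ using Lemma \ref{punctured disc} with $k=-1$, and cut off. The remainder vanishes near $Z$, so the inverse just constructed applies to it. \stop

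\subsection{A linear gluing theorem}

\begin{thm}\label{linear}
Let $\cK$ be a compact set of very free spheres, and let $C_0>0$. There are $\kappa>0$ and $C$ with the following property. Suppose that
\begin{enumerate}[(a)]
\item $Z=\{z_j\}$ is allowable, $\norm u_{C^3}\leq C_0$, and $u$ has an outer inverse of norm at most $C_0$;
\item $0<\delta\leq\kappa^2\epsilon$, and $f$ is a smooth map equal to $u$ near $\partial\Sigma$, with
\[\abs{f-u}_{1,z}\leq\kappa+C_0\delta/\lambda(z)\quad\text{for all }z;\]
\item there are $v_j\in\cK$ with $\abs{f-v_j(y/\delta)}_{1,z}\leq\kappa$ whenever $\operatorname{dist}(z,z_j)\leq\delta/\kappa$.
\end{enumerate}
Then $\bD_f$ has a right inverse of norm at most $C$.
\end{thm}

\pf First consider a sphere $v\in\cK$. In the coordinate $w=y/\delta$, our local scale is comparable to $1+\abs w$, and our weight to $(1+\abs w)^{3/2}$. Suppose that $\eta$ is a form on the sphere with weighted norm $1$. In the coordinate $t=1/w$, its coefficient is $O(\abs t^{1/2})$, and has bounded $C^{0,1/2}$ seminorm on each disc of radius $\abs t/10$ about $t$. So $\eta$ is bounded in $C^{0,1/2}(\PP^1)$ and vanishes at $\infty$.

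As $v$ is very free, we can solve $\bD_v\xi=(\eta,0,0)$ with $\xi$ bounded in $C^{1,1/2}(\PP^1)$, linearly in $\eta$ and uniformly for $v\in\cK$. Since $\eta(\infty)=0$, the whole $1$-jet of $\xi$ vanishes at $\infty$. Taylor's theorem now bounds $\xi$ in the weighted norm. Call this right inverse $R_j$ when $v=v_j$, and call the outer inverse $R_0$.

Fix a large $\Lambda$, and take $\kappa\leq\Lambda^{-3}$. Choose functions with $\chi_0^2+\sum_j\chi_j^2=1$, where $\chi_j$ equals $1$ on the disc $\abs y\leq\Lambda\delta$ about $z_j$ and is supported in $\abs y\leq\Lambda^2\delta$. Taking the sine and cosine of a fixed function of $\log(\abs y/\delta)/\log\Lambda$, we obtain
\[\abs{d\chi_0}_{0,z},\ \abs{d\chi_j}_{0,z}\leq C/\log\Lambda\ .\]
The supports of the $\chi_j$ are disjoint from each other and from $S\cup\partial\Sigma$.

Identify $f^*TX$ by parallel transport with $v_j^*TX$ on the support of $\chi_j$, and with $u^*TX$ on the support of $\chi_0$. On the latter, $\lambda$ and $\lambda_0$ are comparable, so our norms agree with the outer norms up to bounded factors and the common factor $\delta^{-3/2}$. Put
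\[R'(\eta,a,b):=\chi_0R_0(\chi_0\eta,a,b)+\sum_j\chi_jR_j(\chi_j\eta)\ .\]
At most two terms are nonzero on each of the discs defining our norms. So $\norm{R'}\leq C$, however many points $Z$ has.

The operator $\bD_fR'-1$ consists of terms involving derivatives of the cutoff functions, and of terms involving the difference between the operator for $f$ and that for $v_j$ or $u$. Lemma \ref{local estimates} and hypotheses (b) and (c) give
\[\norm{\bD_fR'-1}\leq C\Big(\frac1{\log\Lambda}+\kappa+\frac{C_0}\Lambda\Big)\]
with $C$ independent of $\Lambda$. For large $\Lambda$ this is at most $\frac12$, and $R'(\bD_fR')^{-1}$ is the required inverse. \stop

\subsection{Solving the $\dbar$ equation in families}

\begin{thm}\label{nonlinear}
After decreasing $\kappa$ and increasing $C$ in Theorem \ref{linear}, the following also holds. Suppose in addition that $e:=\norm{(\dbar f,0,b)}\leq\kappa$ for some $b$. Then there is a holomorphic map $h=\exp_f\xi$, $2$-regular at $S$, with
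\[\norm\xi\leq Ce,\qquad h|_S=f|_S,\qquad dh|_S=\partial f|_S+b\ .\]
Suppose that $Z$ and $\epsilon$ are fixed, while $\delta$, $S$, $b$ and $f\in C^\infty$ depend continuously on a point of a metric space, and that the hypotheses hold at each point. Then $h$ can be chosen to depend continuously on this point.
\end{thm}

\pf Put $\Psi(\xi):=(F_f(\xi),\xi|_S,\partial\xi|_S-b)$. Then $\norm{\Psi(0)}=e$ and $d\Psi(0)=\bD_f$. Hypothesis (b) bounds $\abs f_{1,z}$ uniformly, and $\abs\xi_{1,z}\leq\norm\xi$. So Lemma \ref{local estimates} gives
\[\norm{d\Psi(\xi)-\bD_f}\leq C\norm\xi\]
for small $\norm\xi$. Let $R$ be the right inverse from Theorem \ref{linear}. If $\kappa$ is small, the map $\eta\mapsto\eta-\Psi(R\eta)$ has derivative of norm at most $\frac12$ on the ball of radius $2e$, and preserves this ball. Its fixed point gives $\xi=R\eta$ with $\Psi(\xi)=0$.

The map $h=\exp_f\xi$ is holomorphic, and therefore smooth. It has the stated $1$-jet at $S$. Moreover, $d\Psi(\xi)R$ is invertible, so $d\Psi(\xi)$ is surjective. At a zero of $\Psi$, this derivative is $\bD_h$, up to bundle isomorphisms and an invertible triangular change in the two components at $S$. So $h$ is $2$-regular.

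In a family, locally trivialize the bundles and their boundary conditions. The operators $\bD_f$ are then continuous in operator norm. This includes the case that $S$ moves, because $\partial\xi$ is H\"older continuous. A right inverse $R$ at one point gives a continuous family $R(\bD_fR)^{-1}$ of right inverses nearby. On a small enough neighborhood their norms are at most a fixed multiple of the bound in Theorem \ref{linear}. Convex combinations of right inverses are right inverses, so a partition of unity gives a global continuous family, uniformly bounded. The fixed point is then continuous. \stop

\begin{cor}\label{dense}
Let $\cK\subset\cT$ be compact, let $u$ and $S$ be as in Lemma \ref{net inverse}, and let $\epsilon$ be small, depending on $\cK$ and $C_0$. Consider a comb on $u$ whose attaching points form a net and whose spheres are in $\cK$. Suppose that either
\begin{enumerate}[(i)]
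\item $\delta=\epsilon^{8/5}$ and $\abs b\leq C_0$; or
\item $0<\delta\leq\epsilon^{8/5}$, $b=0$, and $u$ is holomorphic.
\end{enumerate}
Then there is a holomorphic map $h$, $2$-regular at $S$, with $h|_S=u|_S$ and $dh|_S=\partial u|_S+b$. Its uniform distance from $f_\delta$ is at most $C\epsilon^{1/10}$ in case (i), and at most $C\delta^{1/6}$ whenever (ii) holds. For a fixed net, $h$ can be chosen continuously in any family of such data.
\end{cor}

\pf Lemma \ref{net inverse} gives hypothesis (a) of Theorem \ref{linear}. We have $\delta^{2/3}\leq\epsilon^{16/15}\leq\epsilon/10$, so Lemma \ref{error} applies and gives (b) for $f=f_\delta$. Hypothesis (c) holds because $f_\delta=v_j(y/\delta)$ on $\abs y\leq\delta^{2/3}$. In case (i), both $\norm{\dbar f_\delta}$ and the norm of $b$ are at most a constant times
\[\delta^{1/6}+\epsilon^{5/2}\delta^{-3/2}=\epsilon^{4/15}+\epsilon^{1/10}\ .\]
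In case (ii), $e\leq C\delta^{1/6}$. Now apply Theorem \ref{nonlinear}. \stop

\section{Very free spheres}\label{spheres}

\subsection{Producing and propagating teeth}

\begin{lemma}\label{tooth}
Every point of $G$ is $\ev$ of a tooth.
\end{lemma}

\pf Let $v$ be very free, with $v(\infty)=x$. On $\PP^1$, take $u\equiv x$, $Z=\{1,-1\}$ and $S=\{\infty\}$, and fix $\epsilon$. Lemma \ref{finite inverse} provides an outer inverse. For small $\delta$, put
\[v_+(z):=v\Big(\frac{z-1}\delta\Big),\qquad v_-(z):=v\Big(-\frac{z+1}\delta\Big),\qquad f:=\pi(v_++v_--x)\ .\]
The derivatives of $v_\pm$ at $\infty$ cancel, so $f(\infty)=x$ and $df(\infty)=0$.

On the hemisphere $\re z\geq0$, the map $v_--x$ is $O(\delta)$ with all its derivatives, and $\abs{v_+-x}_{1,z}\leq C\delta/\lambda$. The symmetric statement holds on the other hemisphere. So hypotheses (b) and (c) of Theorem \ref{linear} hold for small $\delta$, with spheres obtained from $v$ by fixed linear reparametrizations.

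To estimate $\dbar f$ on the first hemisphere, consider the map $(p,q)\mapsto\pi(p+q-x)$, for $p,q\in X$ and $q$ near $x$. Its derivative in $p$ is complex linear when $q=x$. Its derivative in $q$ is complex linear when $p=q=x$. Since $v_\pm$ are holomorphic, it follows that
\[\abs{\dbar f}_{0,z}\leq C\delta\abs{dv_+}_{0,z}+C(\delta/\lambda)\abs{dv_-}_{0,z}\leq C\delta^2/\lambda\ .\]
Hence $\norm{\dbar f}\leq C\delta^{1/2}$. Theorem \ref{nonlinear} with $b=0$ gives a tooth at $x$. \stop

\noindent\emph{Proof of Theorem \ref{approximation}:} By Lemma \ref{tooth}, the submersion $\ev:\cT\longrightarrow X$ is surjective. So there is a compact $\cK\subset\cT$ whose image contains $u(\Sigma)$. Attach teeth from $\cK$ along a net, and apply case (i) of Corollary \ref{dense}, choosing $b$ to give the prescribed derivatives. The pregluing equals $u$ outside $O(\epsilon^{-2})$ discs of radius $2\epsilon^{16/15}$. Their total area is $O(\epsilon^{2/15})$. For small $\epsilon$, short geodesics join $h$ to the pregluing. \stop

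\noindent\emph{Proof of Theorem \ref{criterion}(\ref{crit1}):} The set $G=\ev(\cT)$ is open. Suppose that a holomorphic sphere $u$ meets $G$. After reparametrizing, it is enough to show that $u(\infty)\in G$.

Apply Lemma \ref{finite inverse} to $U=u^{-1}(G)\setminus\{\infty\}$, fix $\epsilon$ so that the resulting set $Z$ is allowable, and attach a tooth at each point of $Z$. By Lemma \ref{error}, Theorem \ref{nonlinear} applies to $f_\delta$ with $b=0$ when $\delta$ is small. It gives a very free sphere $h$ with $h(\infty)=u(\infty)$.

If $X$ is chain connected and $G$ is nonempty, it follows along a chain that $G=X$. Conversely, if $G=X$, Theorem \ref{approximation} gives a sphere through any two points. \stop

\subsection{Families of teeth}

\

The map $\ev:\cT\longrightarrow X$ is not proper, and we have no reason to think that it is a fibration. The following substitute is what allows us to work with parameters.

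\begin{prop}\label{lifting}
If $(X,J)$ is rationally connected, every continuous map from a contractible finite CW complex to $X$ lifts continuously to $\cT$.
\end{prop}

\pf We first lift smooth maps $g:I^d\longrightarrow X$ from cubes, by induction on $d$. The case $d=0$ is Lemma \ref{tooth}.

Write a point of $I^d$ as $(p,t)\in I^{d-1}\times I$. By induction, each $g(\cdot,t)$ lifts. As $\ev$ is a submersion, this lift extends to nearby values of $t$. So $I$ is covered by finitely many closed intervals $I_i$, for which $g$ has a lift $V_i$ on $I^{d-1}\times I_i$. The union $\cK$ of the images of these lifts is compact.

Let $\tau:\PP^1\longrightarrow I$ be the height function, scaled to have image $I$, and let $\gamma:I\longrightarrow\PP^1$ be a meridian, parametrized so that $\tau(\gamma(t))=t$. Put
\[u_p(z):=g(p,\tau(z))\ .\]
For small $\epsilon$, choose a maximal $\epsilon$-separated set $Z$ among the points at distance at least $\epsilon$ from the meridian. For every $t$, this is a net for $S=\{\gamma(t)\}$. For each $z_j\in Z$, choose $i$ with $\tau(z_j)\in I_i$, and attach the tooth $V_i(p,\tau(z_j))$ at $z_j$. These combs depend continuously on $p$, and do not depend on $t$.

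Apply case (i) of Corollary \ref{dense} with $S=\{\gamma(t)\}$ and $b=-\partial u_p(\gamma(t))$. We obtain a continuous family of holomorphic spheres $h_{p,t}$, $2$-regular at $\gamma(t)$, with
\[h_{p,t}(\gamma(t))=g(p,t),\qquad dh_{p,t}(\gamma(t))=0\ .\]
Precomposing with a path of rotations taking $\infty$ to $\gamma(t)$ gives the required lift. This completes the induction.

If $g:I^d\longrightarrow X$ is only continuous, choose a smooth $g':I^d\longrightarrow\mathbb R^m$ with $\abs{g-g'}<r$, where $r$ is small. Then $g$ factors continuously through the smooth map $(p,e)\mapsto\pi(g'(p)+e)$ on the cube $I^d\times[-r,r]^m$, so it lifts. Finally, a contractible finite CW complex is a retract of a cube. \stop

\subsection{Generic almost complex structures}\label{generic}

\

\noindent\emph{Proof of Theorem \ref{criterion}(\ref{crit2}):} If no genus zero stable map passed through two given points, the invariant would vanish. So $(X,J)$ is chain connected for every tame $J$. This is the only property of Gromov--Witten invariants that we use. By part (\ref{crit1}), it remains to show that the tame $J$ admitting a very free sphere form an open dense set. Openness follows from the implicit function theorem.

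For a residual set of tame $J$, all simple spheres are regular, and the matching conditions for simple genus zero stable maps are transverse \cite[Theorem 6.2.6]{MS}. Start with such a $J$. By taking a shortest chain, any two distinct points are the ends $v_1(0)$ and $v_k(\infty)$ of a chain of simple spheres with distinct images and $v_i(\infty)=v_{i+1}(0)$. These chains form countably many manifolds. By Sard's theorem, evaluation at the two ends is a submersion at some chain, which is then $1$-regular at its ends.

Proposition \ref{standard} now shows that every pair in some open subset of $X\times X$ lies on a holomorphic sphere, and hence on a simple one. Using Sard's theorem again, we obtain a simple sphere $v$ that is $1$-regular at $\{0,\infty\}$. We shall make $v$ very free by an arbitrarily small change of $J$.

The image of $dv$ lies in a line subbundle of $v^*TX$ of degree at least $2$, on which $D_v$ restricts to a holomorphic structure \cite{IS}. On this subbundle, the operator with $1$-jet evaluation at $\infty$ is surjective. So $v$ is very free provided that the corresponding operator $\bD^N$ on the quotient bundle is surjective. Evaluation at two points and evaluation of a $1$-jet impose the same number of conditions, so $\bD^N$ has nonnegative index.

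Suppose that $\bD^N$ is not surjective. Then it has a nonzero kernel element $\xi$, and a nonzero functional on its cokernel, represented by $\phi$ as in the proof of Lemma \ref{finite inverse}. Both $\xi$ and $\phi$ have isolated zeros. As $v$ is simple, there is a small disc in $\CC$ on which neither vanishes, and which $v$ embeds away from the rest of the curve.

Let $Y$ be a field of $J$-antilinear endomorphisms of $TX$, supported near the middle of the image of this disc and vanishing along $v$. There are tame almost complex structures $J_t=J+tY+O(t^2\abs Y^2)$. The sphere $v$ is holomorphic for each, with linearized operator $D_v+tB$, where
\[B\xi'=\tfrac12(\nabla_{\xi'}Y)\circ dv\circ j\ .\]
The normal derivative of $Y$ can be chosen freely, so we can arrange that $\re\int\phi\wedge B\xi\neq0$. Then $B$ induces a nonzero map from the kernel of $\bD^N$ to its cokernel, so the dimension of the cokernel drops for small $t\neq0$. After finitely many such changes, $v$ is very free. \stop

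\begin{remark}\label{plane}\upshape
For every tame $J$ on $\CC\PP^2$, any two points lie on an embedded holomorphic sphere with normal bundle of degree $1$ \cite{Gromov}. For such a sphere, $\bD^N$ has index $0$. It is injective, because a nonzero solution has only positive zeros, and so cannot vanish to second order in a bundle of degree $1$. Hence every tame $J$ on $\CC\PP^2$ is rationally connected.
\end{remark}

\section{Stabilization}\label{stabilization}

\subsection{Gluing families of combs}

\

Let $(P,Q)$ be a pair of countable, locally finite simplicial complexes. If $P$ is infinite, small constants below are to be read as small positive continuous functions on $P$.

Call $(f,h)$ a \emph{close pair} if $f:P\longrightarrow\cC$ and $h:Q\longrightarrow\cH$ are continuous, and $h_q$ is uniformly close to $f_q$ for $q\in Q$. Short geodesics give a homotopy in $\cC$ from $f|_Q$ to $h$. Extending it over $P$ deforms $f$ to a map of pairs $(P,Q)\longrightarrow(\cC,\cH)$. The homotopy class of this map is unchanged by homotopies of close pairs.

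Consider a continuous family of combs over $P$, whose maps $u_p$ form a map of pairs $u:(P,Q)\longrightarrow(\cC,\cH)$, and whose attaching points avoid $z_0$. Over $Q$, each comb is a nodal holomorphic map. It is $1$-regular at $z_0$, since we can solve the linearized equation first on $\Sigma$, and then on each free sphere with the required value at $\infty$.

Proposition \ref{standard} therefore gives a \emph{smoothing}: a family $h_{q,\delta}\in\cH$, for small $\delta>0$, which extends continuously to the combs at $\delta=0$. The pregluing has the same limit, so $(f_\delta,h_\delta)$ is a close pair for small $\delta$. Call the resulting homotopy class of maps of pairs the \emph{gluing} of the family.

The gluing does not depend on the smoothing, and is unchanged by homotopies of the family of combs. Indeed, apply Proposition \ref{standard} over $Q\times[0,1]\times[0,\delta_0]$, with the maps prescribed where $\delta=0$ and over the two ends of the homotopy. Gluing is also compatible with restriction to subcomplexes.

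Let $\boldsymbol\sigma=(\sigma_1,\dotsc,\sigma_N)$ be a list of free spheres with $\sigma_j(\infty)=x_0$. Choose a chart of $\cF$ about each $\sigma_j$, in which $\ev$ is a projection with convex fibers onto a ball about $x_0$. Given $u:(P,Q)\longrightarrow(\cC,\cH)$, choose a small disc about $z_0$ that each $u_p$ maps into all these balls. At $N$ distinct points of the punctured disc, attach spheres from the respective charts. Define $u\#\boldsymbol\sigma$ to be the gluing of this family of combs.

\begin{lemma}\label{associative}
Let $P$ be finite. The class $u\#\boldsymbol\sigma$ depends only on the class of $u$ and on the unordered list of components of $\ev^{-1}(x_0)\subset\cF$ containing the $\sigma_j$. Moreover,
\[(u\#\boldsymbol\sigma)\#\sigma'=u\#(\boldsymbol\sigma,\sigma')\ .\]
\end{lemma}

\pf Configurations of framed points in a punctured disc form a connected space, the points can be moved arbitrarily close to $z_0$, and the fibers of the charts are convex. So any two choices give homotopic families of combs. The class is also locally constant in each $\sigma_j$. This proves the first statement.

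For the second, attach the sphere near $\sigma'$ within a smaller disc about $z_0$, which contains none of the other attaching points. Use plumbing parameter $\delta'$ for this sphere, and $\delta$ for the others. Proposition \ref{standard} extends the combs over $Q$ to a family $h_{q,\delta,\delta'}$ for all small $\delta,\delta'\geq0$. For positive parameters, this forms a close pair with the pregluing $f_{p,\delta,\delta'}$. Setting $\delta'=\delta$ gives $u\#(\boldsymbol\sigma,\sigma')$.

On the other hand, fix a small $\delta>0$. Then $h_{q,\delta,0}$ is a comb with one sphere, lying in the chart about $\sigma'$ and attached in the smaller disc. Its restriction to $\Sigma$ is a smoothing of the comb formed by $u_q$ and the spheres $\boldsymbol\sigma$. Extend this restriction over $P$ to a representative of $u\#\boldsymbol\sigma$ uniformly close to $f_{p,\delta}$, and extend the sphere over $P$ within its chart. The pregluing of this family of combs is uniformly close to $f_{p,\delta,\delta'}$, and $h_{q,\delta,\delta'}$ is a smoothing of it. So the same close pair, for $\delta'$ much smaller than $\delta$, represents $(u\#\boldsymbol\sigma)\#\sigma'$. Increasing $\delta'$ to $\delta$ gives the required homotopy. \stop

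\subsection{The stable homotopy type}

\begin{thm}\label{compression}
Suppose that $(X,J)$ is rationally connected, and let $P$ be finite. For each $u:(P,Q)\longrightarrow(\cC,\cH)$, there is a list $\boldsymbol\sigma$ such that $u\#\boldsymbol\sigma$ is represented by a map taking all of $P$ into $\cH$.
\end{thm}

\pf On $\cH$ the $C^0$ and $C^\infty$ topologies agree. After a homotopy fixed on $Q$, we may therefore assume that each $u_p$ is smooth, and depends continuously on $p$ in $C^\infty$.

Choose finitely many closed topological discs $B_i\subset\Sigma$, each containing a neighborhood of $z_0$, whose interiors relative to $\Sigma$ cover $\Sigma$. The map $(p,z)\mapsto u_p(z)$ descends to the contractible finite complex
\[(P\times B_i)/(P\times\{z_0\})\ .\]
By Proposition \ref{lifting}, it has a lift $V_i$ to $\cT$. Note that $V_i(p,z_0)$ is a tooth $\sigma_i$ at $x_0$, independent of $p$. Let $\cK$ be the union of the images of the $V_i$. This compact set has been fixed before the choice of $\epsilon$.

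Now take $\epsilon$ small, and choose a net $Z$ for $S=\{z_0\}$. For each $z_j\in Z$, choose $i(j)$ with $z_j$ in the interior of $B_{i(j)}$, and attach the tooth $V_{i(j)}(p,z_j)$ to $u_p$ at $z_j$. This gives a family of combs over $P$.

We can move the points $z_j$, one at a time, to positions close to $z_0$. Each moves within the interior of its disc $B_{i(j)}$, avoiding $z_0$ and the other points, and carries with it the tooth given by $V_{i(j)}$. This is a homotopy of families of combs. So the gluing of our family is $u\#\boldsymbol\sigma$, where $\boldsymbol\sigma=(\sigma_{i(j)})_j$.

Put $\delta_1=\epsilon^{8/5}$, and apply Corollary \ref{dense} to the combs on the net, with $b=0$, over the parameter space
\[\big(P\times\{\delta_1\}\big)\cup\big(Q\times(0,\delta_1]\big)\ .\]
We obtain a continuous family $h_{p,\delta}\in\cH$, uniformly close to $f_{p,\delta}$. Over $Q$, the distance between them is $O(\delta^{1/6})$, so $h_{q,\delta}$ is a smoothing of the combs. Thus $(f_\delta,h_\delta|_Q)$ is a close pair for every $\delta\in(0,\delta_1]$, and represents $u\#\boldsymbol\sigma$. At $\delta=\delta_1$, the map $h$ is defined and close to $f$ over all of $P$. So this class is represented by $p\mapsto h_{p,\delta_1}\in\cH$. \stop

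\noindent\emph{Proof of Theorem \ref{main}:} Both $\cC$ and $\cH$ have the homotopy type of countable CW complexes. Choose a countable, locally finite simplicial pair with a map $\iota$ to $(\cC,\cH)$ that is a weak equivalence on both spaces, and use it as a model for $(\cC,\cH)$. Then $\iota\#\sigma$ determines a self-map of this model. This is the map $\#\sigma$ of the introduction, and on maps from finite pairs it induces the operation studied above. Form the telescopes $\cH^+\subset\cC^+$ using the sequence $\sigma_k$.

After a homotopy making all maps constant near $z_0$, the operation $\#\sigma$ on $\cC$ inserts a fixed copy of $\sigma$ into a small disc. This is a homotopy equivalence, whose inverse inserts a representative of $-[\sigma]\in\pi_2(X,x_0)$. So the inclusion of the first stage $\cC\longrightarrow\cC^+$ is a weak equivalence.

Any map $(D^d,S^{d-1})\longrightarrow(\cC^+,\cH^+)$, with $d\geq0$, is homotopic to a map $u$ into a single stage, say the one just before $\#\sigma_k$. Theorem \ref{compression} provides a list $\boldsymbol\sigma$ for $u$. For large $l$, the components containing this list all occur, with multiplicity, among those of $\sigma_k,\dotsc,\sigma_l$. A map taking all of $P$ into $\cH$ still does so after further gluing. By Lemma \ref{associative}, it follows that $u\#\sigma_k\#\dotsb\#\sigma_l$ is homotopic, as a map of pairs, into $\cH$. Hence $\cH^+\longrightarrow\cC^+$ is a weak equivalence. \stop

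\noindent\emph{Proof of Corollary \ref{converse}:} If $X$ is chain connected, apply Theorems \ref{criterion} and \ref{main}.

For the converse, let $G_0$ be the component of $G$ containing $x_0$. By Theorem \ref{criterion}(\ref{crit1}), every holomorphic sphere meeting $G_0$ lies in $G_0$. So $G_0$ is a rationally connected almost complex manifold, with the same space $\cH$ and the same stabilization as $X$. Theorem \ref{main} gives $\cH^+\simeq\Omega^2G_0$.

If $\cH^+\longrightarrow\Omega^2X$ is a weak equivalence, then $\pi_k(G_0)\longrightarrow\pi_k(X)$ is an isomorphism for $k\geq2$. The universal cover of $G_0$ is then weakly equivalent to $X$. It has nonzero homology in degree $2n$, so it is compact. Therefore $G_0$ is both compact and open, and equals $X$. So $X$ is rationally connected, and hence chain connected. \stop

\end{document}
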